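\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\Gnd}{\mathcal G_{n,d}}
\newcommand{\ex}{\mathbf E}
\newcommand{\pr}{\mathbf P}
\newcommand{\ve}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{The colourability threshold of random regular graphs\\ of growing degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $d\to\infty$ with $d\le n/\log^{20}n$. We locate, to within $o(1)$, the degree at which the random $d$-regular graph on $n$ vertices stops being $k$-colourable. It lies one unit below the first moment bound. For $d=o(\sqrt n)$ this is $(2k-1)\log k-1$, the value predicted by the cavity method. Consequently the chromatic number is asymptotically almost surely a single explicit integer, unless $d$ is within $o(1)$ of one of these thresholds. The proof applies the second moment method to colourings weighted so that each cluster counts about once.
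\end{abstract}

\section{Introduction}

The chromatic number $\chi$ of a sparse random graph can be located with great accuracy. For $\mathcal G(n,p)$, a line of work begun by Shamir and Spencer~\cite{SS} and continued by Alon and Krivelevich~\cite{AK} confines it to two consecutive integers when $p<n^{-1/2-\eps}$. Achlioptas and Naor~\cite{AN} identified these integers for $p=c/n$. Such statements hold asymptotically almost surely (a.a.s.), that is, with probability tending to $1$ as $n\to\infty$.

Let $\Gnd$ be the uniformly random $d$-regular graph on $[n]$, with $dn$ even. For fixed $d$, a first moment bound of Molloy and Reed shows that $\Gnd$ is a.a.s.\ not $k$-colourable if $d>(2k-1)\log k$. Improving on Achlioptas and Moore~\cite{AM}, Kemkes, P\'erez-Gim\'enez and Wormald~\cite{KPW} proved that it is a.a.s.\ $k$-colourable if $d<2(k-1)\log(k-1)$. This leaves two possible values of $\chi$, and one value for about half of all $d$. Coja-Oghlan, Efthymiou and Hetterich~\cite{CEH}, building on~\cite{CV}, narrowed the undecided range to
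\[
(2k-1)\log k-2\log2-o_k(1)\ \le\ d\ \le\ (2k-1)\log k-1+o_k(1).
\]
The cavity method~\cite{ZK} predicts that the right-hand end is the threshold. Ayre, Coja-Oghlan and Greenhill~\cite{ACG} proved the non-colourability half of that prediction for every $k$.

For growing $d$, the asymptotic value of $\chi(\Gnd)$ was found in~\cite{FL,CFRR,KSVW}. Ben-Shimon and Krivelevich~\cite{BK} proved two-point concentration for $d=o(n^{1/5})$, and left open the problem of locating the two values.

We determine the threshold itself for growing $d$. Put $N=\binom n2$, and let $P_m(h)=\binom{N-h}m/\binom Nm$ be the probability that a uniformly random graph with $m$ edges avoids $h$ given pairs. A \emph{colouring} is any map $\sigma:[n]\to[k]$. If its class sizes are $a_1,\dots,a_k$, put $f(\sigma)=\sum_i\binom{a_i}2$. Define
\[
E_k(m)=\frac1{k!}\sum_\sigma P_m(f(\sigma)),\qquad m_k=\max\{m:E_k(m)\ge1\},\qquad d_k=d_k(n)=\frac{2m_k}n .
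\]
Thus $d_k$ is the first moment bound on the average degree, with colourings counted up to renaming the colours.

\begin{thm}\label{main}
Fix $\eps>0$, and let $d=d(n)\to\infty$ with $d\le n/\log^{20}n$. Let $k$ be the smallest integer such that $d\le d_k-1-\eps$. Then $\chi(\Gnd)$ is a.a.s.\ $k-1$ or $k$. It is a.a.s.\ $k$ unless $|d-(d_{k-1}-1)|<\eps$.
\end{thm}

So the threshold for $k$-colourability is $d_k-1+o(1)$. By Proposition~\ref{loc} below, for $d=o(\sqrt n)$ this equals $(2k-1)\log k-1+o(1)$. The theorem does not decide between the two values when $d$ is within $o(1)$ of a threshold. For fixed large $d$ it gives, by letting $d$ grow slowly, limiting probability $1-o_d(1)$ rather than $1$. The exponent $20$ has not been optimised.

The theorem follows from two propositions.

\begin{prop}\label{loc}
Let $k\to\infty$ with $k=O(n/\log^{20}n)$.
\begin{description}
\item{(a)} $d_k=(2k-1)\log k+O(k^{-1}\log k+k^2n^{-1}\log^2n)$.
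\item{(b)} If $2m/n=2k\log k+o(k)$, then $\log E_k(m)=(1+o(1))(m_k-m)/k+O(1)$.
\item{(c)} $d_{k+1}-d_k\ge(2-o(1))\log k$.
\end{description}
\end{prop}

\begin{prop}\label{mom}
Fix $0<\eps<1/2$. Let $k\to\infty$, $k\le n/\log^{20}n$, $d=2k\log k+o(k)$ and $m=dn/2$.
\begin{description}
\item{(a)} If $E_k(m)\le e^{(1/2-\eps)n/k}$, then $\Gnd$ is a.a.s.\ not $k$-colourable.
\item{(b)} If $E_k(m)\ge e^{(1/2+\eps)n/k}$, then there is a random variable $Y$ on $\Gnd$, vanishing on graphs that are not $k$-colourable, with $\ex Y^2\sim(\ex Y)^2>0$.
\end{description}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
For bounded $j$ the usual first moment bound gives $d_j=O(1)$. With Proposition~\ref{loc}(a), this shows that $k\to\infty$ and $k\le\lceil d/\log d\rceil$. Since $d_{k-1}-1-\eps<d<d_k$, it also gives $d=2j\log j+o(j)$ for $j\in\{k-2,k-1,k\}$. For these $j$, Proposition~\ref{loc}(b) reads
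\[
\log E_j(dn/2)=(1+o(1))(d_j-d)\frac n{2j}+O(1).
\]
Proposition~\ref{mom}(b) and Chebyshev's inequality now give $\chi\le k$ a.a.s. Proposition~\ref{mom}(a) gives $\chi>j$ a.a.s.\ whenever $d\ge d_j-1+\eps$. By Proposition~\ref{loc}(c), this condition always holds for $j=k-2$.
\end{proof}

The shift by one unit has a simple cause. In a typical proper colouring about $n/k$ vertices can take a second colour, so colourings occur in exponentially large clusters. Our variable $Y$ halves the weight of a colouring for each available recolouring. The idea of counting clusters comes from the cavity method, and was made rigorous for other problems by Ding, Sly and Sun~\cite{DSS}. The weights are exponentially small, and the main difficulty is to show that the weights of two unrelated colourings are uncorrelated up to a factor $1+o(1)$.

In place of the pairing model we use recursions for ratios of graph counts, a method due to Liebenau and Wormald~\cite{LW}. Lemma~\ref{avoid} uses the maximum entropy scaling of~\cite{BH}, and is related to the enumeration of factors by Isaev and McKay~\cite{IM}. Locally extremal colourings were used in first moment arguments by Achlioptas and Molloy~\cite{AMo}. For the first moment threshold in dense random graphs, see Heckel and Panagiotou~\cite{HP}.

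Section~\ref{s:first} proves Proposition~\ref{loc}, and Section~\ref{s:sys} develops the enumeration tools. Section~\ref{s:non} proves Proposition~\ref{mom}(a), and the last two sections prove Proposition~\ref{mom}(b). Throughout,
\[
a=n/k,\quad L=\log k,\quad p=m/N,\quad w=\lceil3\sqrt a\,\rceil,\quad \eta=L^{-8},\quad \Lambda(h)=\log P_m(h).
\]

\section{First moment: proof of Proposition~\ref{loc}}\label{s:first}

The least value $f_{\min}=n(a-1)/2+O(k)$ of $f$ is attained by the colourings with the largest multinomial coefficient. Hence
\begin{equation}\label{sand}
(n+1)^{-k}k^nP_m(f_{\min})\le k!\,E_k(m)\le k^nP_m(f_{\min}).
\end{equation}
Since $\Lambda(h)=\sum_{i<m}\log(1-h/(N-i))$, for $pa=O(L)$ we obtain
\[
\log E_k(m)=nL+m\log(1-1/k)+O(k\log^2n).
\]
As $E_k$ is decreasing, (a) follows.

Now let $pa=2L+o(1)$. Call a colouring \emph{tame} if any two class sizes differ by less than $w$. Consider the size vectors with $a_i-a_j\ge w$, and move $\lfloor w/2\rfloor$ units from $a_i$ to $a_j$. This map is injective, does not decrease the multinomial coefficient, and lowers $f$ by at least $(w^2-1)/4$. Since $P_m(h-1)\ge e^pP_m(h)$, these vectors contribute at most $k^{-3}E_k(m)$. So tame colourings contribute at least half of $E_k(m)$. For tame $\sigma$,
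\[
\frac{P_{m+1}(f(\sigma))}{P_m(f(\sigma))}=1-\frac{f(\sigma)}{N-m}=1-\frac{1+o(1)}k.
\]
Together with $E_k(m_k)\ge1>E_k(m_k+1)$, this gives (b).

For (c), take a tame $\sigma$ and give a new colour to a set of $s=\lfloor a\rfloor$ vertices. By Markov's inequality, at least half of the $\binom ns\ge k^s$ sets contain only $O(a^2/k)$ monochromatic pairs. For these, $f$ drops by $(1/2-o(1))a^2$. Each new colouring arises at most $k^s$ times. Therefore $E_{k+1}(m_k)\ge e^{(1-o(1))aL}$, and (b) applied to $k+1$ gives (c).\qed

\section{Forbidden pairs and watched sets}\label{s:sys}

From now on the hypotheses of Proposition~\ref{mom} are in force. Thus $pa=2L+o(1)$ and $a\ge\log^{20}n$. The quantities $p$, $pw$, $w/a$ and every fixed negative power of $k$ are $O(\eta)$.

Let $\theta\in[0,1)$ be bounded away from $1$. A \emph{system} $I$ consists of a graph $\Gamma$ of allowed pairs on $[n]$, integer degrees $0\le b_v\le d$, and for each vertex $v$ a family of sets \emph{watched} by $v$. Writing $\Gamma(v)$ for the neighbourhood of $v$ in $\Gamma$, we require:
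\begin{description}
\item{(S1)} $|\Gamma(v)|=n-O(a)$ for all $v$, and the \emph{deficiency} $\sum_v(d-b_v)$ is $O(d\log n)$;
\item{(S2)} $v$ watches at most $2k$ sets, each of size at most $2a$, and no vertex lies in three of them;
\item{(S3)} each set watched by $v$ contains at least $0.9a$ vertices of $\Gamma(v)$, and any two of these sets share at most $a/10$ vertices.
\end{description}
A vertex \emph{misses} a set if it has no neighbour in it. A subgraph of $\Gamma$ with degrees $b$ receives a factor $1-\theta$ for each pair $(v,A)$ such that $v$ watches and misses $A$. Let $Z(I)$ be the total weight of these subgraphs.

Call $I$ even or odd according to the parity of $\sum b_v$, and write $I\pm\ve_v$ for the result of changing $b_v$ by one. For even $I$, let $\pi_{uv}(I)$ be the probability of the edge $uv$ when a subgraph is chosen in proportion to its weight. If $v$ watches $A$, let $\rho_I(v,A)$ be the probability that $v$ misses $A$ in the system where $v$ has stopped watching $A$. Stopping divides $Z(I)$ by $1-\theta\rho_I(v,A)$. Call $v$ \emph{calm} if $b_v=(1-O(\eta))d$ or $v$ watches nothing.

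\begin{lemma}\label{crude}
\begin{description}
\item{(a)} If $I$ is even, then $Z(I)>0$ and $\pi_{uv}(I)=O(p)$. This does not require \textup{(S3)}.
\item{(b)} If $I$ is odd and $b_u,b_x\ge1$, then $Z(I-\ve_u)/b_u$ and $Z(I-\ve_x)/b_x$ have ratio $\Theta(1)$. The ratio is $1+O(\eta)$ if $u$ and $x$ are calm.
\item{(c)} If $I$ is even, $uv\in\Gamma$ and $u,v$ are calm, then $\pi_{uv}(I)=(1+O(\eta))b_ub_v/(dn)$.
\item{(d)} If $I$ is even and $b_v=(1-O(\eta))d$, then $\rho_I(v,A)=\exp(-p|A\cap\Gamma(v)|+O(L\eta))\le k^{-3/2}$.
\end{description}
\end{lemma}

\begin{proof}
Let $I$ be even and $u\ne v$. In a graph counted by $Z(I-\ve_u-\ve_v)$, choose an oriented edge $xy$ disjoint from $\{u,v\}$ such that $ux$ and $vy$ are allowed non-edges. Require also that deleting $xy$ makes neither end miss a watched set. Only $O(d(a+d)+kn)=o(dn)$ oriented edges are excluded. Replacing $xy$ by $ux,vy$ does not decrease the weight, and can be undone in at most $b_ub_v$ ways. Hence
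\begin{equation}\label{switch}
Z(I-\ve_u-\ve_v)\le2b_ub_vZ(I)/(dn).
\end{equation}

Let $K$ be odd and $y\in\Gamma(u)$. Obtain $K'$ from $K-\ve_y$ by letting each of $u,y$ stop watching the sets that contain the other. Deleting the edge $uy$ shows that
\begin{equation}\label{pin}
\pi_{uy}(K+\ve_u)Z(K+\ve_u)=M_K(u,y)Z(K-\ve_y),\qquad M_K(u,y)=(1-\pi_{uy}(K'))\frac{Z(K')}{Z(K-\ve_y)},
\end{equation}
where the right side of the first identity is read as $0$ if $Z(K-\ve_y)=0$. The last fraction lies between $1$ and $(1-\theta)^{-4}$. So \eqref{switch} gives $\pi_{uy}=O(p)$, and then $1-O(p)\le M_K(u,y)=O(1)$.

For odd $I$, put $K=I-\ve_u-\ve_x$ and sum \eqref{pin} over $y$:
\begin{equation}\label{rec}
b_uZ(I-\ve_x)=\sum_{y\in\Gamma(u)}M_K(u,y)Z(K-\ve_y),\qquad
b_xZ(I-\ve_u)=\sum_{y\in\Gamma(x)}M_K(x,y)Z(K-\ve_y).
\end{equation}
By \eqref{switch}, each term is an $O(1/n)$ fraction of its sum. The $O(a)$ indices not common to both sums are therefore negligible, which proves the first claim of (b). In particular, moving a unit of degree preserves positivity of $Z$. So does lowering the degrees at the ends of an existing edge, and so does forbidding a pair, since $\pi_{uv}<1$. Starting from the $d$-regular graphs on $[n]$, we obtain (a).

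Now \eqref{pin} gives $\pi_{uy}=\Theta(b_ub_y/(dn))$ for all allowed pairs. So far (S3) has not been used. All but $O(\eta^{-1}\log n)=O(\eta a)$ vertices have degree at least $(1-\eta)d$. Suppose that $b_v=(1-O(\eta))d$, that $|A|\le2a$ and that $|A\cap\Gamma(v)|\ge a/2$. Forbidding the pairs $vy$, $y\in A$, one at a time expresses the probability that $v$ misses $A$ as a product $\prod_y(1-\pi_{vy})$. This is $e^{-\Omega(pa)}=O(\eta)$. Hence $M_K(u,y)=1+O(\eta)$ for calm $u,y$. Now \eqref{rec} gives the rest of (b), and \eqref{pin} gives (c).

This argument needed only that each watched set contains $a/2$ allowed vertices. By (S3), that remains true when $v$ stops watching $A$ and the pairs $vy$, $y\in A$, are forbidden. Inserting (c) in the product gives (d).
\end{proof}

Introduce the watched sets one at a time and apply (d). If all degrees equal $d$, the mean weight of a uniformly random $d$-factor of $\Gamma$ is seen to be
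\begin{equation}\label{meanwt}
\exp\Big(-(1+O(L\eta))\,\theta\sum_v\ \sum_{A\text{ watched by }v}e^{-p|A\cap\Gamma(v)|}\Big).
\end{equation}

We need two finer estimates. The first involves no watched sets.

\begin{lemma}\label{avoid}
Let $H$ be a graph on $[n]$ with $h$ edges and maximum degree $O(a)$. Let $V(H)$ be the variance of the degree of a uniformly random vertex of $H$. Then, uniformly in $H$,
\[
\log\pr(\Gnd\text{ contains no edge of }H)=\Lambda(h)+\frac{ph}n-(1+O(\eta))\frac p2V(H)+o(1).
\]
\end{lemma}

The second says that a local change to a system has little effect elsewhere. Systems $I,I'$ \emph{agree outside} $U$ if for every $v\notin U$ we have $b_v=b'_v$ and $\Gamma(v)\setminus U=\Gamma'(v)\setminus U$, and the sets watched by $v$ can be paired so that $A\setminus U=A'\setminus U$.

\begin{lemma}\label{local}
Let $I,I'$ agree outside $U$ and have deficiency at most $3d$. Put $\vartheta=\eta$ if $\Gamma=\Gamma'$, and $\vartheta=1$ otherwise. Let $\Delta=\vartheta|U|/n+p\eta$.
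\begin{description}
\item{(a)} If both systems are odd and $u,x\notin U$ have degree $d$, then
\[
\frac{Z(I-\ve_u)}{Z(I-\ve_x)}=(1+O(\Delta))\frac{Z(I'-\ve_u)}{Z(I'-\ve_x)}.
\]
\item{(b)} If both are even and $v\notin U$ has degree at least $d-1$, then $\rho_I(v,A)-\rho_{I'}(v,A')=O(\Delta)$.
\end{description}
\end{lemma}

One more piece of notation will be useful. To \emph{join $y$ to $v$} is to lower $b_y$ by one and let $y$ stop watching the sets that contain $v$. For $S\subseteq\Gamma(v)$, let $I_S$ be the system in which every $y\in S$ is joined to $v$, while $v$ has degree $0$ and watches nothing. If $W_v(S)$ is the weight contributed by $v$ when its neighbourhood is $S$, then
\begin{equation}\label{expand}
Z(I)=\sum_{|S|=b_v}W_v(S)Z(I_S).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{avoid}]
Let $\Gamma$ be the complement of $H$. For $\xi\in\mathbb R^n$ put
\[
t_{uv}=e^{\xi_u+\xi_v},\qquad p_{uv}=\frac{t_{uv}}{1+t_{uv}},\qquad \varphi_H(\xi)=\sum_{uv\in\Gamma}\log(1+t_{uv})-d\sum_v\xi_v,
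\]
with $t_{uv}=p_{uv}=0$ for $uv\notin\Gamma$. Let $\xi^\circ$ be the constant vector for which $p_{uv}=p$ on $\Gamma$, and let $\mathcal B=\{\xi:\|\xi-\xi^\circ\|_\infty\le\eta\}$. Let $Q$ be the identity plus the matrix with all entries $1/n$.

On $\mathcal B$ the Hessian of $\varphi_H$ is $d(Q+E)$, where $E$ is symmetric with absolute row sums $O(\eta)$. Also $\|\nabla\varphi_H(\xi^\circ)\|_\infty=O(d/k)$. So $\xi\mapsto\xi-Q^{-1}\nabla\varphi_H(\xi)/d$ is a contraction of $\mathcal B$ into itself, and the convex function $\varphi_H$ attains its minimum $\varphi^*_H$ in $\mathcal B$. The Hessian estimate gives, for $\xi\in\mathcal B$ and $\gamma=\nabla\varphi_H(\xi)$,
\begin{equation}\label{quad}
\varphi_H(\xi)-\varphi_H^*=(1+O(\eta))\,\gamma^\top Q^{-1}\gamma/(2d).
\end{equation}
At the minimiser, $\sum_vp_{uv}=d$ for every $u$. We claim that with these $p_{uv}$, a uniformly random $d$-factor of $\Gamma$ satisfies
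\begin{equation}\label{sharp}
\pi_{uv}=p_{uv}(1+O(\eta/n)).
\end{equation}

Assume this for the moment. Add a pair $uv$ to $H$ to form $H'$, and apply \eqref{quad} to $H'$ at the minimiser of $\varphi_H$. There the gradient is $-p_{uv}(\ve_u+\ve_v)$, so
\[
\log(1-\pi_{uv})=\log(1-p_{uv})+O(p\eta/n)=\varphi^*_{H'}-\varphi^*_H+p/n+O(p\eta/n).
\]
Building up $H$ one edge at a time, we find that the required logarithm is $\varphi_H^*-\varphi_\emptyset^*+ph/n+O(L\eta)$.

Next apply \eqref{quad} at the constant vector with $p_{uv}=m/(N-h)$. There $\gamma_v$ is $-m/(N-h)$ times the centred degree of $v$ in $H$. By Stirling's formula, $\varphi_H=\log\binom{N-h}m+\frac12\log(2\pi m)+o(1)$ at this point. The lemma follows.

It remains to prove \eqref{sharp}. Identify systems on $\Gamma$ that watch nothing with their degree vectors, and put $\tilde Z(b)=e^{\xi\cdot b}Z(b)$. For odd $c$ write $j_y=d-c_y$, and define $\zeta_c(y)$, when $c_y\ge1$, by
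\[
\tilde Z(c-\ve_y)=c_y(1-j_y/n)\zeta_c(y).
\]
Over vectors of deficiency at most $j$, let
\[
\alpha_j=\max|\zeta_c(x)/\zeta_c(y)-1|,\qquad\beta_j=\max|\pi_{uv}(b)-p_{uv}b_ub_v/d^2|.
\]
By Lemma~\ref{crude}, both are $O(\eta)$ for $j=O(\log n)$. Put $\delta_j=(j+1)^2\eta/n$.

Let $c$ be odd with deficiency at most $j$, and let $uy\in\Gamma$ with $c_y\ge1$. Since $t_{uy}/d=(1+O(\eta))/n$,
\[
1-\pi_{uy}(c-\ve_y)=(1-p_{uy})\Big(1+\frac{j_u+j_y+1}n+O(\beta_{j+1}+\delta_j)\Big).
\]
So \eqref{pin} becomes
\begin{equation}\label{term}
\pi_{uy}(c+\ve_u)\tilde Z(c+\ve_u)=p_{uy}c_y\zeta_c(y)\Big(1+\frac{j_u+1}n\Big)\big(1+O(\beta_{j+1}+\delta_j)\big).
\end{equation}
Let $T_c(u)=\sum_yp_{uy}c_y\zeta_c(y)$. We have $\sum_yp_{uy}c_y=d^2(1+O(\delta_j))$ and $\sum_y|p_{uy}-p_{xy}|=O(\eta d)$. Hence, for any $y$ with $c_y\ge1$,
\[
T_c(u)=d^2\zeta_c(y)(1+O(\alpha_j+\delta_j)),\qquad T_c(u)/T_c(x)=1+O(\eta\alpha_j+\delta_j).
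\]
Dividing \eqref{term} by its sum over $y$ gives, for even $b$ of deficiency at most $j$,
\begin{equation}\label{marg}
\pi_{uv}(b)=\frac{p_{uv}b_ub_v}{d^2}\big(1+O(\alpha_{j+1}+\beta_{j+2}+\delta_j)\big).
\end{equation}
Now sum \eqref{term} over $y$ for the vector $c'=c-\ve_u-\ve_x$, as in \eqref{rec}. This gives
\[
\frac{\zeta_c(x)}{\zeta_c(u)}=\frac{T_{c'}(u)\,(1+\frac{j_u+2}n)(1-\frac{j_u}n)}{T_{c'}(x)\,(1+\frac{j_x+2}n)(1-\frac{j_x}n)}\big(1+O(\beta_{j+3}+\delta_j)\big)=1+O(\eta\alpha_{j+2}+\beta_{j+3}+\delta_j).
\]
As $p=O(\eta)$, the last two displays imply $\alpha_j+\beta_j=O(\eta(\alpha_{j+5}+\beta_{j+5})+\delta_j)$. Iterating $\lceil3\log n\rceil$ times yields $\alpha_j+\beta_j=O(\eta/n)$ for bounded $j$. Then \eqref{marg} with $j=0$ is \eqref{sharp}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{local}]
Call a vertex \emph{full} if its degree is at least $(1-\eta)d$. Consider all pairs of systems on the given $\Gamma,\Gamma'$ that agree outside $U$ and have deficiency at most $3(i+1)d$. Let $\alpha_i$ be the largest absolute logarithmic difference between the two ratios in (a), over full $u,x\notin U$. Let $\beta_i$ be the largest absolute difference in (b), over $v\notin U$ of degree at least $(1-\eta)d-1$.

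For $i=O(\log n)$, Lemma~\ref{crude} gives $\alpha_i,\beta_i=O(\eta)$, so we may assume $|U|\le n/2$. The number of vertices that are not full is $O((i+1)/\eta)=O((i+1)p\eta n)$.

To bound $\alpha_i$, divide both sums in \eqref{rec} by $Z(K-\ve_{y_0})$, where $y_0\notin U\cup\{u,x\}$ is full. Write $z_y=Z(K-\ve_y)/Z(K-\ve_{y_0})$. Every term is now $O(1)$, and is $1+O(\eta)$ if $y$ is full. Pass from $I$ to $I'$. The indices $y$ that lie in $U\cup\{u,x\}$ or are not full change each sum by $O((i+1)\Delta n)$.

For any other $y$, the coefficient $M_K$ is a product of at most four factors $(1-\theta\rho)^{-1}$ and a factor $1-p+O(p\eta)$. It therefore changes by $O(\beta_{i+1}+p\eta)$, while $z_y$ changes by $O(\alpha_{i+1})$. The coefficient vectors of the two sums are at $\ell_1$-distance $O(\eta n)$. So the changes in the $z_y$ have the same relative effect on both sums, up to $O(\eta\alpha_{i+1})$. Thus
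\[
\alpha_i=O\big((i+1)\Delta+\eta\alpha_{i+1}+\beta_{i+1}\big).
\]

To bound $\beta_i$, let $v$ stop watching $A$ and $A'$. Let $U'$ consist of $U$ and the vertices that are not full. We show that
\begin{equation}\label{rhodiff}
|\rho_I(v,A)-\rho_{I'}(v,A')|=k^{-3/2}\,O\big(p|U'|+d(\alpha_{i+1}+\beta_{i+1})\big).
\end{equation}
By Lemma~\ref{crude}(d), we may assume that $p|U'|$ is smaller than a small constant. By Lemma~\ref{crude}(a), $v$ has a neighbour in $U'$ with probability $O(p|U'|)$, and this is also true conditionally on $v$ missing $A$. So conditioning on $v$ missing $U'$ changes each $\rho$ by a factor $1+O(p|U'|)$.

After this conditioning, the neighbourhood $S$ of $v$ ranges over the same sets in both systems, with the same $W_v(S)$ in \eqref{expand}. Replacing one element of $S$ multiplies $Z(I_S)$ by a ratio as in (a) and at most four factors $(1-\theta\rho)^{\pm1}$. It therefore changes $\log(Z(I_S)/Z(I'_S))$ by $O(\alpha_{i+1}+\beta_{i+1})$. Any two sets $S$ are linked by at most $d$ replacements, and \eqref{rhodiff} follows.

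Since $dk^{-3/2}\le\eta$, the two bounds combine to give
\[
\alpha_i+\beta_i=O\big((i+1)\Delta+\eta(\alpha_{i+2}+\beta_{i+2})\big).
\]
Iterating $\lceil2\log n\rceil$ times gives $\alpha_0+\beta_0=O(\Delta)$.
\end{proof}

\section{Rigid colourings: proof of Proposition~\ref{mom}(a)}\label{s:non}

Let $H_\sigma$ be the graph of pairs that are monochromatic under $\sigma$. By Lemma~\ref{avoid}, a given set of $s=\lfloor2a\rfloor$ vertices is independent with probability at most $k^{-(2-o(1))s}$. As $\binom ns\le(ek)^s$, a.a.s.\ there is no such independent set. We may therefore restrict attention to colourings with all classes smaller than $2a$. For these, Lemma~\ref{avoid} gives
\[
\pr(\sigma\text{ is proper})\le e^{O(L)}P_m(f(\sigma)).
\]

In a $k$-colourable graph, choose a proper colouring that maximises $f$ among those with no empty class. It is \emph{rigid}: no vertex in a class of size at least two misses another class that is at least as large as its own. Permuting the colours gives $k!$ rigid proper colourings. It suffices to show that their expected number is $o(k!)$.

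By \eqref{sand} and $P_m(h+1)\le e^{-p}P_m(h)$, the colourings with $\sum(a_i-a)^2\ge ka^2/L^3$ contribute at most
\[
(n+1)^ke^{-\Omega(ka/L^2)}E_k(m)\le e^{-a}E_k(m)
\]
to $E_k(m)$, so they can be ignored. In any other colouring, all but $k/\sqrt L$ classes have size within $a/L^{5/4}$ of $a$. Call these classes normal.

Let $\Gamma$ be the complement of $H_\sigma$. Let each vertex of a normal class watch every other normal class that is at least as large as its own. There are at least $(1/2-o(1))nk$ watched sets in all, each with $e^{-p|A|}\sim k^{-2}$. By \eqref{meanwt} with $\theta=1-\eps$, the conditional probability that a proper $\sigma$ is rigid is at most $e^{-(1-\eps-o(1))a/2}$. The expected number of rigid proper colourings is therefore at most $k!\,e^{-\eps a/2+o(a)}$.\qed

\section{Joint weights}

Let $W_\sigma=2^{-F}$, where $F$ is the number of pairs $(v,j)$ with $j\ne\sigma(v)$ such that $v$ misses class $j$. For tame $\sigma,\tau$ with class sizes $a_i,a_j'$, define
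\[
\omega(\sigma)=\ex(W_\sigma\mid\sigma\text{ proper}),\qquad\omega(\sigma,\tau)=\ex(W_\sigma W_\tau\mid\sigma,\tau\text{ proper}).
\]
The \emph{cell} $(i,j)$ is the set $\sigma^{-1}(i)\cap\tau^{-1}(j)$, and $r_{ij}$ is its size. Put
\[
\mu=a/k,\qquad D=1+w/k+\max_{i,j}|r_{ij}-\mu|.
\]

\begin{lemma}\label{weights}
\begin{description}
\item{(a)} $\omega(\sigma)=e^{-a/2+o(a)}$ and $\omega(\sigma,\tau)\le e^{-a/2+o(a)}$.
\item{(b)} If $\max r_{ij}\le a/20$, then $\omega(\sigma,\tau)\le\omega(\sigma)\omega(\tau)e^{O(a/L^7)}$.
\item{(c)} If $D=O(a/L^5)$, then $\omega(\sigma,\tau)=\omega(\sigma)\omega(\tau)\exp\big(O(L^2D(w+D)/a)+o(1)\big)$.
\end{description}
\end{lemma}

\begin{proof}
Apply \eqref{meanwt} with $\theta=1/2$. It gives $\log\omega(\sigma)=-(1+O(L^{-7}))nke^{-pa}/2$, and $nke^{-pa}\sim a$. Forbidding the pairs of $H_\tau$ as well only increases the terms $e^{-p|A\cap\Gamma(v)|}$, which proves (b). For the second part of (a), discard $W_\tau$. Also let each $v$ stop watching the $O(1)$ classes $i$ with $r_{i\tau(v)}>a/20$, so that (S3) holds.

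For (c), let $\theta\in[0,1/2]$. Let $I$ be the system with all degrees $d$, with $\Gamma$ the complement of $H_\sigma\cup H_\tau$, and in which each vertex watches all classes of $\sigma$ and $\tau$ except its own two. For a vertex $v$, let $\nu_v$ be the distribution on $d$-subsets of $\Gamma(v)$ proportional to $Z(I_S)$. By \eqref{expand},
\begin{equation}\label{deriv}
\log\omega(\sigma,\tau)=\int_0^{1/2}\sum_v\frac{\ex_{\nu_v}\,\partial_\theta W_v}{\ex_{\nu_v}W_v}\,d\theta .
\end{equation}
Fix $v$, say in cell $(i,i')$, and write $\nu=\nu_v$.

\smallskip\noindent\emph{Approximating $\nu$.}
For $y\in\Gamma(v)$, let $\zeta_y$ be the value of $Z$ after joining $y$ to $v$ in $I-\ve_v$. If $|S|=d-1$, then $I_S$ and $I-\ve_v$ have the same $\Gamma$ and agree outside $S\cup\{v\}$. So Lemma~\ref{local} gives
\begin{equation}\label{swap}
\frac{\nu(S\cup\{y\})}{\nu(S\cup\{y'\})}=(1+O(p\eta))\frac{\zeta_y}{\zeta_{y'}}\qquad(y,y'\in\Gamma(v)\setminus S).
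\end{equation}
By Lemma~\ref{crude}, $\zeta_y/\zeta_{y'}=1+O(\eta)$. We also have
\begin{equation}\label{field}
\zeta_y/\zeta_{y'}=1+O(D/a).
\end{equation}
To see this, let $y,y'$ lie in cells $(j,l),(j',l')$. The transpositions $(j\,j')$ and $(l\,l')$ act on the cells, fixing that of $v$ and moving at most $4k$ of them. Match the vertices of corresponding cells as far as possible, with $y$ matched to $y'$. This gives an involution of $[n]$ that fixes $v$ and leaves a set $U$ of $O(kD)$ vertices unmatched. The image of $I-\ve_v$ under this involution agrees with $I-\ve_v$ outside $U$, and has $\zeta_y$ and $\zeta_{y'}$ interchanged. Lemma~\ref{local} gives $(\zeta_y/\zeta_{y'})^2=1+O(kD/n+p\eta)$, which implies \eqref{field}.

Let $x$ be the probability distribution on $\Gamma(v)$ proportional to $\zeta$. We compare it with two distributions on the $(k-1)^2$ cells $(j,l)$ with $j\ne i$ and $l\ne i'$. One is the uniform distribution $\bar x$, and the other is
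\[
x^0(j,l)=\frac{a_j}{n-a_i}\cdot\frac{a'_l}{n-a'_{i'}} .
\]
We have $r_{jl}=a_ja'_l/n+O(D)$ for all $j,l$. By \eqref{field}, the masses that $x$ and $x^0$ give to any one cell, row or column differ by $O(D/n)$.

For $J\subseteq[k]\setminus\{i\}$ and $J'\subseteq[k]\setminus\{i'\}$, let $A=A_{J,J'}$ be the part of $\Gamma(v)$ in the rows $J$ or the columns $J'$. Put $s=|J|+|J'|$. Then
\begin{equation}\label{dist}
x(A)-x^0(A)=O(s^2D/n),\qquad x^0(A)-\bar x(A)=O(sw/n).
\end{equation}
Let $q_A$ be the largest value of $(1-t)^{d-2}$ for $t\in\{x(A),x^0(A),\bar x(A)\}$. For $s\le L$ we have $q_A\le(O(k^{-2}))^s$, and for all $s$ we have $q_A\le(O(k^{-2}))^{\max(|J|,|J'|)}$. Hence, for every constant $C\ge1$,
\begin{equation}\label{summable}
\sum_{J,J':\,s\ge1}C^sq_A\le\sum_{1\le s\le L}\frac{(O(1/k))^s}{s!}+\sum_{s>L}\frac{(O(1))^s}{s!}=O(1/k).
\end{equation}

\smallskip\noindent\emph{The probability of missing $A$.}
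Suppose first that $s\le k/10$. Condition successively on $S$ avoiding each element of $A$. Let $R$ be the set still available at some stage, so that $|R|\ge n/2$, and let $\pi_y$ be the current probability that $y\in S$. By \eqref{swap}, each vertex of $R$ lies in $S$ with probability $O(p)$, even given that another specified vertex does. Apply \eqref{swap} to the sets containing exactly one of $y,y'$, and use $\zeta_y/\zeta_{y'}=1+O(\eta)$. This gives $\pi_y/\pi_{y'}=(1+O(p\eta))\zeta_y/\zeta_{y'}$. Since $\sum_{y\in R}\pi_y=d$, we get $\pi_y=(1+O(p\eta))\,d\,x(y)/x(R)$, and so
\[
\log(1-\pi_y)=d\log\Big(1-\frac{x(y)}{x(R)}\Big)-\frac{p^2}2+O\big(p^2(\eta+s/k)\big).
\]
Sum over $y\in A$, using $|A|=O(sa)$ and $|A|=sa+O(s^2(a\eta+D))$. With $\kappa=e^{-ap^2/2}$, we obtain, for some constant $C$,
\begin{equation}\label{miss}
\nu(S\cap A=\emptyset)=\kappa^s(1-x(A))^d+O\big(C^sq_A\,p^2(a\eta+D)\big).
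\end{equation}

Now let $s>k/10$. If $k\ge\log n$, both probabilities are at most $(O(k^{-2}))^{\lfloor k/20\rfloor}$. The fewer than $4^k$ such terms then contribute $O(n^{-3})$ to the sums below. If $k<\log n$, then \eqref{swap} gives $\nu(S)=(1+O(d^2/n))\,d!\prod_{y\in S}x(y)$. Comparison with $d$ independent samples from $x$ then gives \eqref{miss} with error $O(q_Ad^2/n)$, which is within the stated bound.

\smallskip\noindent\emph{Replacing $x$ by $x^0$.}
Expand $(1-t)^d$ about $t=\bar x(A)$. By \eqref{dist},
\[
(1-x(A))^d-(1-x^0(A))^d=-d(1-\bar x(A))^{d-1}\big(x(A)-x^0(A)\big)+O\big(s^4q_A\,p^2D(w+D)\big).
\]
Sum over all $J,J'$ of given sizes. The linear terms cancel exactly, because $\bar x(A)$ is constant and every cell is covered equally often.

We have $W_v(S)=\sum_{J,J'}(-\theta)^s\mathbf 1[S\cap A_{J,J'}=\emptyset]$, and $x^0$ is a product distribution. So \eqref{summable} and \eqref{miss} give
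\[
\ex_\nu W_v=\phi_v^\sigma(\theta)\phi_v^\tau(\theta)+O\Big(\frac{p^2}k\big(a\eta+D(w+D)\big)\Big),\qquad
\phi_v^\sigma(\theta)=\sum_J(-\theta\kappa)^{|J|}\Big(1-\sum_{j\in J}\frac{a_j}{n-a_i}\Big)^d .
\]
In the same way, $\ex_\nu\partial_\theta W_v$ equals $\partial_\theta(\phi_v^\sigma\phi_v^\tau)$ with the same error. Also $\phi_v^\sigma=1+O(1/k)$. Substituting in \eqref{deriv},
\[
\log\omega(\sigma,\tau)=\sum_v\log\big(\phi_v^\sigma(\tfrac12)\phi_v^\tau(\tfrac12)\big)+O\big(L^2\eta+L^2D(w+D)/a\big).
\]
The same proof applies to $\sigma$ alone, with classes in place of cells, $J'=\emptyset$ and $|U|=O(w)$. It gives $\log\omega(\sigma)=\sum_v\log\phi_v^\sigma(\frac12)$ within the same error, and likewise for $\tau$. This proves (c).
\end{proof}

\section{Second moment: proof of Proposition~\ref{mom}(b)}

Tame colourings have at most $(k+1)^{2w+1}=e^{o(a)}$ different multisets of class sizes. Choose the multiset that contributes most to $E_k(m)$. Let $\cK$ be the set of colourings having it, and let $f$ be their common value of $f(\sigma)$. Then
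\begin{equation}\label{many}
|\cK|P_m(f)/k!\ge e^{(1/2+\eps-o(1))a}.
\end{equation}
Let $Y=\sum_{\sigma\in\cK}W_\sigma\mathbf 1[\sigma\text{ proper}]$. Fix $\sigma\in\cK$, and let $\tau\in\cK$ be uniformly random. By symmetry,
\begin{equation}\label{ratio}
\frac{\ex Y^2}{(\ex Y)^2}=\ex_\tau\big(e^\Phi R\big),\qquad e^\Phi=\frac{\pr(\sigma,\tau\text{ proper})}{\pr(\sigma\text{ proper})^2},\qquad R=\frac{\omega(\sigma,\tau)}{\omega(\sigma)^2}.
\end{equation}
We must show that this is at most $1+o(1)$. Relabelling the colours of $\tau$ changes nothing, so when convenient we condition on its class sizes $a'_j$.

Let $g=\sum\binom{r_{ij}}2$ be the number of edges of $H_\sigma\cap H_\tau$. Its mean is $g_0=f^2/N=a^2/2+O(a)$. Let $X,X',X''$ be the degrees of a uniformly random vertex in $H_\sigma$, $H_\tau$ and $H_\sigma\cap H_\tau$. Below, $\Cov$ refers to this random vertex. The degree in $H_\sigma\cup H_\tau$ is $X+X'-X''$, and $p$ times the variance of $X$ or $X'$ is $O(L)$. With $\Psi(g)=\Lambda(2f-g)-2\Lambda(f)$, Lemma~\ref{avoid} gives
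\begin{equation}\label{Phi}
\Phi\le\Psi(g)+O(L),\qquad\Phi\le\Psi(g)+O\big(p|\Cov(X,X')|+pwD\big)+o(1).
\end{equation}

The function $\Psi$ is concave, and $\Psi'=p(1+O(\eta))$ on $[0,f]$. Put $x=f/N$ and $y_i=i/N$. Then
\[
\Psi(g_0)=\sum_{i<m}\log\frac{((1-x)^2-y_i)(1-y_i)}{(1-x-y_i)^2}=\sum_{i<m}\log\Big(1-\frac{x^2y_i}{(1-x-y_i)^2}\Big)\le-\frac{p^2g_0}2+o(1).
\]
So with $\lambda_0=\Psi'(g_0)$ and $\lambda_1=\Psi'(f)$,
\begin{equation}\label{tangent}
\Psi(g)\le\lambda_0(g-g_0)-\lambda_0^2a^2/4+o(1),\qquad\Psi(g)\le-\Lambda(f)-\lambda_1(f-g).
\end{equation}

Call a cell \emph{big} if $r_{ij}\ge0.9a$, and let $B$ be the number of big cells. No two big cells share a row or a column. Put $D_0=a/L^5$, and call $\tau$ \emph{typical} if
\[
\max|r_{ij}-\mu|\le D_0\qquad\text{and}\qquad|\Cov(X,X')|\le a/L^3.
\]
Let $\cT$ denote this event. The next three lemmas are proved later in the section.

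\begin{lemma}\label{FK}
For $0\le t\le1.05p$ we have $\ex(e^{t(g-g_0)};B=0)\le e^{O(a/L^7)}$. Moreover,
\[
\ex(e^{\lambda_0(g-g_0)};1\le B\le k/20)\le e^{-0.8a}.
\]
\end{lemma}

\begin{lemma}\label{stein}
For $0\le t\le1.02p$ we have $\ex(e^{t(g-g_0)};\cT)\le(1+o(1))e^{t^2a^2/4}$.
\end{lemma}

\begin{lemma}\label{near}
The sum of $e^{-\lambda_1(f-g)}\omega(\sigma,\tau)$ over all $\tau\in\cK$ with $B>k/20$ is at most $k!\,e^{-a/2+o(a)}$.
\end{lemma}

We also use two standard tail bounds. The Chernoff bound for hypergeometric variables~\cite[Theorem~2.10]{JLR} gives
\begin{equation}\label{tail}
\pr(D\ge y)\le2k^2e^{-\Omega(\min(y,\,y^2k/a))}\qquad\text{for }y\ge D_1:=\sqrt a/L^3 .
\end{equation}
Next, $\Cov(X,X')$ has mean zero, and changes by $O(w^2/n)=O(1/k)$ when two vertices exchange their $\tau$-colours. By Azuma's inequality for random permutations, it exceeds $a/(2L^3)$ in absolute value with probability $e^{-\Omega(n/L^6)}$.

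Let $\cT'$ be defined like $\cT$, with both bounds halved. Then $\cT'$ fails with probability $e^{-\Omega(D_0)}$. By H\"older's inequality and Lemma~\ref{FK},
\begin{equation}\label{bdry}
\ex(e^{t(g-g_0)};B=0,\ \cT'\text{ fails})\le e^{-\Omega(D_0)}\qquad(0\le t\le1.02p).
\end{equation}

We now split \eqref{ratio} into six ranges. In each we use \eqref{Phi} and \eqref{tangent}. Lemma~\ref{weights}(a) gives $R\le e^{a/2+o(a)}$ throughout.

\begin{enumerate}
\item \emph{$\tau$ is typical and $D\le D_1$.} Here $\Phi\le\Psi(g)+o(1)$, and $R=1+o(1)$ by Lemma~\ref{weights}(c). By Lemma~\ref{stein}, the contribution is at most $1+o(1)$.

\item \emph{$\tau$ is typical and $D>D_1$.} For $D_1\le y=O(D_0)$ we have $L^2y(w+y)/a=o(\min(y,y^2k/a))$, and this minimum is at least $L^7y/D_1$. Summing \eqref{tail} over dyadic ranges and using Lemma~\ref{weights}(c), we get $\ex(R^{101};\cT,D>D_1)\le e^{-\Omega(L^7)}$. H\"older's inequality and Lemma~\ref{stein} with $t=1.01\lambda_0$ bound the contribution by $e^{O(L^2)-\Omega(L^7)}$.

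\item \emph{$\tau$ is not typical and $\max r_{ij}\le a/20$.} By Lemma~\ref{weights}(b) and \eqref{bdry}, the contribution is at most $e^{O(a/L^7)-\Omega(D_0)}$.

\item \emph{$B=0$ and $\max r_{ij}>a/20$.} This event has probability at most $k^2(O(1/k))^{a/20}$. By H\"older's inequality and Lemma~\ref{FK}, the contribution is at most $e^{-\Omega(aL)}$.

\item \emph{$1\le B\le k/20$.} By Lemma~\ref{FK}, the contribution is at most $e^{-0.3a+o(a)}$.

\item \emph{$B>k/20$.} By Lemma~\ref{near} and \eqref{many}, the contribution is at most
\[
\frac{e^{O(L)}\,k!\,e^{-a/2+o(a)}}{|\cK|P_m(f)\,\omega(\sigma)^2}\le e^{-\eps a+o(a)} .
\]
\end{enumerate}
The total is at most $1+o(1)$, as required.\qed

\medskip
We turn to the three lemmas. The first uses the Fortuin--Kasteleyn expansion.

\begin{proof}[Proof of Lemma~\ref{FK}]
Let $z=e^t-1$, and let $c_s$ be the sum of $z^{|E|}$ over connected graphs $([s],E)$. Choosing a spanning tree shows that $c_s\le s^{s-2}z^{s-1}e^{ts^2/2}$. For $3\le s<0.9a$ we have $ts^2/2\le0.96L(s-3)+O(1)$; by convexity it is enough to check the endpoints. If $y=O(\mu)$, then $zy=O(L/k)$, and a geometric series gives
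\begin{equation}\label{conn}
\sum_{3\le s<0.9a}c_s\frac{y^s}{s!}=O(z^2y^3).
\end{equation}

In each cell that is not big, expand $e^{t\binom{r_{ij}}2}=(1+z)^{\binom{r_{ij}}2}$ as a sum over graphs, and group by connected components. The expectation of $e^{tg}$ on either event is then bounded by a sum over families of disjoint vertex sets. Each set lies in a class of $\sigma$ and is assigned a $\tau$-colour. A set of size $s$ is either \emph{small}, with $2\le s<0.9a$ and weight $c_s$, or big, with weight $e^{t\binom s2}$. There are $B$ big sets.

Let $s_1$ and $s_2$ be the total sizes of the small and the big sets. The probability that $\tau$ gives all the assigned colours is at most the product of $(a'_j)_s/n^s$ over the sets, multiplied by
\[
\frac{n^{s_1+s_2}}{(n)_{s_1+s_2}}\le e^{(s_1+s_2)^2/n}\le e^{2s_1^2/n+2s_2^2/n}\le\big(e^{2\gamma s_1}+e^{3s_1-\gamma n}\big)e^{0.11s_2}.
\]
Here $\gamma>0$ is arbitrary, and we used $B\le k/20$. Now drop the requirement of disjointness. By \eqref{conn}, for $1\le y\le e^3$ the families of small sets, with an extra factor $y^{s_1}$, sum to at most
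\[
\exp\Big(\sum_{i,j}\sum_{2\le s<0.9a}c_sy^s\frac{(a_i)_s(a'_j)_s}{s!\,n^s}\Big)\le\exp\big(zg_0y^2+O(aL^2/k)\big).
\]
We have $zg_0=O(aL)$. Take $\gamma=CL/k$ with $C$ a large constant, so that the term containing $e^{-\gamma n}$ is negligible. The small sets then contribute at most $\exp(tg_0+O(L^2+aL^2/k))$. This proves the first claim.

Now let $t=\lambda_0$ and $\hat a=\lfloor a+w\rfloor$. Consider big sets of size $r=\hat a-u$ in a given cell. We have $\binom{a_i}r(a'_j)_r\le\hat a!\,\hat a^u/u!^2$ and $tr^2/2\le r(L+o(1))-0.8Lu$. So their total weight is
\[
\binom{a_i}r\frac{(a'_j)_r}{n^r}e^{t\binom r2+0.11r}\le e^{-0.89a+o(a)}\frac{(a^2k^{-0.8})^u}{u!^2}\le e^{-0.89a+o(a)}.
\]
There are at most $k^2n=e^{o(a)}$ choices of $i,j,r$. Hence the nonempty families of big sets sum to at most $e^{-0.89a+o(a)}$, and the second claim follows.
\end{proof}

The next proof uses exchangeable pairs, in the manner of Stein and of Chatterjee~\cite{Ch}.

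\begin{proof}[Proof of Lemma~\ref{stein}]
Let $u,v$ be independent uniformly random vertices. Let $y_u+\mu$ be the number of vertices outside $\{u,v\}$ in cell $(\sigma(u),\tau(u))$, and let $x_u+\mu$ be the number in cell $(\sigma(u),\tau(v))$. Define $y_v,x_v$ symmetrically. Exchanging $\tau(u)$ and $\tau(v)$ interchanges $x$ with $y$, and increases $g$ by $\delta=x_u+x_v-y_u-y_v$. Counting triples of vertices gives, for fixed $\tau$,
\begin{equation}\label{drift}
\ex_{u,v}(y_u-x_u)=\frac{2(n-1)}{n^2}(g-g_0)-\frac{\Cov(X,X')}n .
\end{equation}

Write $\av\xi=\ex(\xi e^{t(g-g_0)};\cT)$ and $\psi(t)=\av1$, so that $\psi'=\av{g-g_0}$. The exchange preserves the distribution of $\tau$. It can move $\tau$ into or out of $\cT$ only if $B=0$ and $\cT'$ fails. By \eqref{bdry}, for any monomial $\xi$ of degree at most two,
\begin{equation}\label{exch}
\av{\xi(y,x)}=\av{\xi(x,y)e^{t\delta}}+O(n^{-10}).
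\end{equation}
Put $\epsilon_1=L^{-3}$. On $\cT$ we have $t\delta=O(tD_0)=O(\epsilon_1)$. Let
\[
\tilde x=r_{\sigma(u)\tau(v)}-\mu,\qquad\tilde y_u=r_{\sigma(u)\tau(u)}-1-\mu,\qquad\Sigma=\av{\tilde x^2}+\mu\psi+n^{-10}.
\]
The variables $x_u,y_u$ differ from $\tilde x,\tilde y_u$ by $O(1)$, and only when $u$ and $v$ share a colour. That has probability $O(1/k)=O(\mu/a)$. Hence $\av{x_u^2}=\av{\tilde x^2}+O(\epsilon_1\Sigma)$, and \eqref{exch} gives $\av{y_u^2}=O(\Sigma)$.

The average of $\tilde x$ over either one of $u,v$ is $O(w/k)=O(\sqrt{\mu/k})$. So, by Cauchy--Schwarz, $\av{x_uy_u}$ and $\av{x_uy_v}$ are $O(\epsilon_1\Sigma)$. By \eqref{exch} and the independence of $u$ and $v$,
\[
\av{x_ux_v}=\av{\tilde y_u\tilde y_v}+O(\epsilon_1\Sigma+n^{-10})=\av{(2g/n-\mu)^2}+O(\epsilon_1\Sigma+n^{-10}).
\]
A last application of \eqref{exch} gives
\begin{equation}\label{steinmain}
\av{y_u-x_u}=\av{x_u(e^{t\delta}-1)}+O(n^{-10})=t\big(\av{\tilde x^2}+\av{(2g/n-\mu)^2}+O(\epsilon_1\Sigma)\big)+O(n^{-10}).
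\end{equation}

We want an upper bound on $\psi'$, so assume $t>0$ and $\psi'>0$. Since $\sum(r_{ij}-\mu)^2=n+2(g-g_0)+O(a)$, we have
\[
\av{\tilde x^2}=(1+O(\epsilon_1))(n\psi+2\psi')/k^2 .
\]
Next, $2g_0/n=\mu+O(1/k)$, and $|g-g_0|=O(nD_0)$ on $\cT$. Also $\av{|g-g_0|}\le\psi'+2/t$, because $ye^{-ty}\le1/t$ for $y\ge0$. Thus
\[
\av{(2g/n-\mu)^2}=O\big(D_0(\psi'+1/t)/n+\psi/k^2\big).
\]
Insert these estimates in \eqref{drift} and \eqref{steinmain}. On the right, $\psi'$ has coefficient $O(t\mu+tD_0)=O(\epsilon_1)$, so it can be absorbed on the left. We obtain
\[
\psi'\le\big((1+O(\epsilon_1))ta^2/2+O(\epsilon_1a)\big)\psi+O(D_0).
\]
Integrate, using $\psi(0)\le1$, $ta=O(L)$ and $tD_0=o(1)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{near}]
At the cost of the factor $k!$, we may assume that all big cells lie on the diagonal. Let $T$ be the set of indices $i$ for which $(i,i)$ is not big, and let $\ell=|T|<0.95k$. Note that $f-g$ counts the pairs within a class of $\sigma$ that $\tau$ separates, and that $\lambda_1a_i=2L+o(1)$.

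Suppose that $i\notin T$ and that $s_i\le0.11a$ vertices of class $i$ change colour. Then at least $s_i(a_i-s_i)$ pairs of that class are separated. If the colours available to a vertex have total weight $K=\Theta(k)$, the class contributes at most
\begin{equation}\label{leave}
\frac{(\mu'e^{\lambda_1s_i})^{s_i}}{s_i!},\qquad\mu'=a_iKe^{-\lambda_1a_i}\sim\frac{aK}{k^2}.
\end{equation}
The terms with $s_i\le a/L^2$ sum to at most $e^{(1+o(1))\mu'}$. Each later term is at most $k^{-s_i/2}$, and these sum to less than $k^{-2}$.

\smallskip\noindent\emph{The case $\ell\ge1$.}
Let $n_{\rm out}$ count the vertices with $\sigma$-colour in $T$ and $\tau$-colour outside $T$, and let $n_{\rm in}$ count those for which the reverse holds. Then $n_{\rm out}-n_{\rm in}=\sum_{i\in T}(a_i-a_i')\le2w\ell$. Multiply each term by $10^{2w\ell+n_{\rm in}-n_{\rm out}}\ge1$, and drop the constraints on the class sizes of $\tau$. The sum now factorises over the classes of $\sigma$.

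By \eqref{leave} with $K=k+10\ell$, the classes outside $T$ together contribute at most $e^{(1+o(1))a(1+10\ell/k)}$.

For a vertex in a class $i\in T$, the colours have total weight $K'=\ell+(k-\ell)/10$. Normalise so that the colours are chosen independently, each with probability at most $10/k$. No cell in row $i$ is big, so we can expand into connected graphs and apply \eqref{conn}. The class contributes at most
\[
(K')^{a_i}e^{-\lambda_1\binom{a_i}2}e^{O(aL/k)}=(K'/k)^ae^{o(a)}.
\]
There are at most $k^\ell=e^{o(a\ell)}$ choices of $T$. So for given $\ell$, the sum of $e^{-\lambda_1(f-g)}$ is at most $e^{a+o(a\ell)}(K'/k)^{a\ell}$. Here $K'/k\le0.19$ if $\ell\le k/10$, and $K'/k\le0.955$ always. The total over $\ell\ge1$ is at most $e^{-a/2}$, which suffices.

\smallskip\noindent\emph{The case $\ell=0$.}
By \eqref{leave} with $K=k$, the colourings with some $s_i\ge a/\sqrt L$ contribute $e^{-\Omega(a\sqrt L)}$. Consider any other $\tau$. Let $s=\sum s_i\le n/\sqrt L$ be the number of moved vertices, and let $s'_j\le s_j+2w$ be the number that move into colour $j$.

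Let $\mathcal F$ be the set of pairs in which, for some $j$, one vertex moves into $j$ and the other moves out of $j$. Then $|\mathcal F|\le\sum_js_j(s_j+2w)$. Let $\Xi$ be the number of edges of the graph that lie in $\mathcal F$.

Suppose that $\sigma$ and $\tau$ are both proper, and that $v$ moves from $i$ to $j$. Unless $v$ is incident with an edge in $\mathcal F$, it misses both $\sigma^{-1}(j)$ and $\tau^{-1}(i)$. Hence
\[
W_\sigma W_\tau\le4^{-s}\,16^{\Xi}\,W^*.
\]
Here $W^*$ is the weight in the system with $\theta=3/4$, with $\Gamma$ the complement of $H_\sigma\cup H_\tau$, and in which each $v$ watches $A_j=\sigma^{-1}(j)\cup\tau^{-1}(j)$ for all $j\notin\{\sigma(v),\tau(v)\}$. Conditions (S1)--(S3) hold. We have $e^{-p|A_j|}\ge(1-o(1))k^{-2}(1-ps'_j)$. So by \eqref{meanwt}, the conditional mean of $W^*$ is at most $\exp(-3a/4+o(a)+O(sL/k))$.

Let $Z_r$ be the total weight of the graphs of this system with $\Xi=r$. Switch an edge $uv\in\mathcal F$ and an edge $xy$ between unmoved vertices to $ux,vy$. This can be done in at least $rdn/2$ ways, can be undone in at most $|\mathcal F|d^2$ ways, and changes the weight by a bounded factor. So $Z_r\le O(p|\mathcal F|/r)Z_{r-1}$, and the mean of $16^\Xi$ in this system is at most $e^{O(p|\mathcal F|)}$. Therefore
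\[
\omega(\sigma,\tau)\le e^{-3a/4+o(a)}\prod_i\Big(\tfrac14e^{O(p(s_i+w)+L/k)}\Big)^{s_i}.
\]
Multiply by \eqref{leave} and sum over the $s_i$. For $s_i\le a/L^2$, the bracket is $1/4+o(1)$. The terms with $a/L^2<s_i<a/\sqrt L$ are still at most $k^{-s_i/2}$. The sum is thus at most $e^{-3a/4+a/4+o(a)}=e^{-a/2+o(a)}$.
\end{proof}

\end{document}
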